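# Electronic and dynamic properties of the Thue-Morse chain: ballistic spreading with a logarithmic correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spreading law of a wave packet in the Thue-Morse chain, for both the transfer and the diagonal model and for every coupling strength. For every initial site and at every large time $t$, a fraction at least of order $(\ln t)^{-1/2}$ of the packet has travelled a distance proportional to $t$. The dynamic index of the variance is therefore exactly $\gamma=2$. Numerical studies had suggested $1<\gamma<2$, and the known rigorous bound was $\gamma\ge1$ after time averaging. The logarithm is sharp: averaged over initial sites, the variance lies between two constant multiples of $t^2/\sqrt{\ln t}$. We also prove that the periodic approximant of size $N$ has total bandwidth of exact order $(\ln N)^{-1/2}$.

## I. Introduction

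The Thue-Morse words are defined by $W_0=L$ and $W_{l+1}=W_l\overline{W}_l$, where the bar exchanges the letters $L$ and $S$. By a Thue-Morse chain we mean any two-sided sequence whose finite pieces all occur in these words. On it we consider the tight-binding Hamiltonian

$$(H\psi)_n=h_n\psi_{n+1}+h_{n-1}\psi_{n-1}+v_n\psi_n .\tag{1}$$

In the transfer model, $v_n=0$ and $h_n$ takes two positive values $h_L\ne h_S$ according to the $n$th letter. In the diagonal model, $h_n=1$ and $v_L=-v_S=v\neq0$. The spreading of $\psi(t)=e^{-itH}\delta_{n_0}$ is measured by

$$M_p(t;n_0)=\sum_n|n-n_0|^p|\psi_n(t)|^2 .\tag{2}$$

The variance is $V=M_2$, and the dynamic index is $\gamma=\lim\ln V/\ln t$.

The spectrum of the diagonal model is a Cantor set of zero measure, yet it contains a dense set of energies with extended states.$^{1,2}$ Oh$^{3}$ found numerically that the transfer model has the same trace map, and obtained $\gamma\approx1.84$–$1.94$ for the transfer model and $\gamma\approx1.50$–$1.65$ for the diagonal model. The motion was interpreted as superdiffusive, with $\gamma<2$ attributed to the singular spectrum.

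On the rigorous side, Damanik and Tcheremchantsev$^{4}$ proved for the diagonal model that the time average of $M_p$ has growth exponent at least $p-1$. Gerbuz$^{5}$ extended this to finitely supported initial states. To our knowledge this is the best dynamical bound so far, and it does not exclude ordinary diffusion.

The closest spectral result is due to Liu and Lv.$^{6}$ Improving on Liu and Qu,$^{7}$ they showed that the spectrum of the diagonal model has Hausdorff dimension one. They observed that the logarithm of the deviation of the trace map from the Chebyshev map behaves like a random walk without drift, and we use the same picture. Their construction guarantees only a fixed fraction of the energies after each block of iterations, which is a power-law loss in the chain size. We need the exact rate of loss, and obtain it by a different method.

We write $X\lesssim Y$ for $X\le CY$, where $C$ depends only on the model parameters (and on $p$ where it occurs). We write $X\asymp Y$ if also $Y\lesssim X$. For both models and every Thue-Morse chain we prove the following.

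**(a)** There are $\varepsilon,t_0>0$, depending only on the model parameters, such that for every $n_0$ and every $t\ge t_0$,

$$\sum_{|n-n_0|>\varepsilon t}|\psi_n(t)|^2\gtrsim\frac1{\sqrt{\ln t}} .\tag{3}$$

Consequently $\ln M_p/\ln t\to p$ for every $p>0$. In particular $\gamma=2$.

**(b)** For $p\ge1$, $t\ge t_0$, and every block $\mathcal B$ of at least $t$ consecutive sites,

$$\frac1{|\mathcal B|}\sum_{n_0\in\mathcal B}M_p(t;n_0)\asymp\frac{t^p}{\sqrt{\ln t}} .\tag{4}$$

**(c)** The spectrum $\Sigma_l$ of the periodic chain with unit cell $W_l$, $l\geq1$, has Lebesgue measure

$$|\Sigma_l|\asymp l^{-1/2}.\tag{5}$$

No time average is taken in (a) or (b).

Section II proves (c) and constructs a large set of energies with bounded transfer matrices. Section III derives (a) and (b), and Sec. IV is a summary. We use without proof only Floquet theory and textbook facts on harmonic functions and Hardy spaces.$^{8}$

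## II. Electronic Properties of the Thue-Morse chain

### Trace map

The matrix

$$T_n=\frac1{h_n}\begin{pmatrix}E-v_n&-1\\ h_n^2&0\end{pmatrix}$$

sends $(\psi_n,h_{n-1}\psi_{n-1})$ to $(\psi_{n+1},h_n\psi_n)$. It has determinant one and depends only on the $n$th letter. Let $A_l$ and $B_l$ be the products over $W_l$ and $\overline W_l$, so that $A_{l+1}=B_lA_l$ and $B_{l+1}=A_lB_l$. For $l\ge1$ they have a common half-trace $a_l$, and $\Sigma_l=\{E:|a_l|\le1\}$.

Direct multiplication gives $A_1-B_1=2\lambda K$, with $K$ traceless and $K^2=1$. In the transfer model,

$$a_1=\frac{E^2-h_L^2-h_S^2}{2h_Lh_S},\qquad \lambda=\frac{|h_L^2-h_S^2|}{2h_Lh_S}.$$

In the diagonal model, $a_1=(E^2-v^2-2)/2$ and $\lambda=|v|$.

Put $\mu=\sqrt{1+\lambda^2}$ and write $A_1,B_1=a_1+X\pm\lambda K$. The Cayley-Hamilton identities $(X\pm\lambda K)^2=a_1^2-1$ give $XK=-KX$ and $X^2=a_1^2-\mu^2$.

We parametrize the energies with $|a_1|\le\mu$ by $a_1=\mu\cos x$, $0\le x\le\pi$. Then $E=\pm E(x)$, where

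$$E(x)=\sqrt{2(h_L^2+h_S^2)}\,\cos(x/2)\quad\text{or}\quad E(x)=|\mu+e^{ix}|$$

in the two models respectively. Both functions are Lipschitz, with nonzero derivative on $(0,\pi)$.

For $0<x<\pi$ set $b_1=\mu\sin x$, $c_1=\lambda$, and $J=X/b_1$, so that $J^2=-1$ and $JK=-KJ$. Induction gives

$$A_l,B_l=a_l+b_lJ\pm c_lJ^{l-1}K,\tag{6}$$

$$a_{l+1}=1-2b_l^2,\qquad b_{l+1}=2a_lb_l,\qquad c_{l+1}=2b_lc_l,\qquad a_l^2+b_l^2=1+c_l^2.\tag{7}$$

A related expansion in Pauli matrices was used in Ref. 9.

An eigenvector of $K$ with eigenvalue 1, together with its image under $J$, forms a basis that can be chosen continuously in $x$. In this basis $K=\mathrm{diag}(1,-1)$ and $J$ is the rotation by $\pi/2$. Hence, in this basis,

$$\|A_l\|,\ \|B_l\|\le\sqrt{1+c_l^2}+|c_l|\le e^{|c_l|}.\tag{8}$$

Equation (7) yields the familiar trace map

$$a_{l+1}=4a_{l-1}^2(a_l-1)+1\qquad(l\ge2),\tag{9}$$

which, being a polynomial identity, holds for all $E$. If $|a_1|>\mu$, then $a_2=1+2(a_1^2-\mu^2)>1$, and Eq. (9) gives $a_l>1$ for all $l\ge2$. The parametrization thus covers $\Sigma_l$ for $l\ge2$.

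From now on we regard $a_l,b_l,c_l$ as real trigonometric polynomials in $x$, of degree at most $2^{l-1}$. On the circle $\mathbb R/2\pi\mathbb Z$ define

$$\sigma_l=\{x:|a_l(x)|\le1\},\qquad\Omega_l=\sigma_l\cup\sigma_{l+1}.$$

Outside $\Omega_l$ we have $|a_l|>1$ and $a_{l+1}<-1$, hence $a_{l+2}<-7$. So the sets $\Omega_l$ decrease.

A finitely supported approximate eigenvector of $H$ is, after a translation, also one for all sufficiently long periodic approximants. Therefore

$$\operatorname{spec}H\subset\Sigma_l\cup\Sigma_{l+1}\qquad(l\ge2).\tag{10}$$

### Reflection and transmission amplitudes

Let $z=x+iy$ with $y\ge0$, and let $w=e^{iz}$. Define

$$\zeta_l=a_l-ib_l,\qquad\tau_l=1/\zeta_l,\qquad r_l=c_l/\zeta_l .$$

On the real axis $|\tau_l|^2+|r_l|^2=1$, so these play the role of transmission and reflection amplitudes. We have $\tau_1=w/\mu$, $r_1=\lambda w/\mu$, and by Eq. (7),

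$$\zeta_{l+1}-1=-2ib_l\zeta_l,\qquad\tau_{l+1}=\frac{\tau_l^2}{1-r_l^2},\qquad r_{l+1}=ir_l(1-\tau_{l+1}).\tag{11}$$

If $\tau_l$ and $r_l$ are analytic for $|w|\le1$, then $|r_l|<1$ there by the maximum principle, so $\tau_{l+1}$ and $r_{l+1}$ are analytic too. Thus all of them are analytic and bounded by one. The only zero of $\tau_l$ is at $w=0$, and it has order $2^{l-1}$.

It follows that $b_l\tau_l$ is analytic in the disc, whence $|b_l|\le|\zeta_l|$. Likewise $(a_l+ib_l)\tau_l$ is analytic and has modulus one on the circle. It is a Blaschke product of degree $2^l$, so its phase is strictly monotone. Hence the zeros of $a_l$ and $b_l$ are real, simple, and interlacing. The zeros of $c_l=\lambda\prod_{j<l}2b_j$ are among those of $b_l$.

We call the interval between two consecutive zeros of $b_l$ a *cell of level $l$*. It contains exactly one zero of $a_l$, which we call its *center*. Since $b_{l+1}=2a_lb_l$, the center divides the cell into two cells of level $l+1$, its *children*.

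The main tool is the function

$$f_l=\ln\frac\mu\lambda-\sum_{j=2}^l\operatorname{Log}(1-\tau_j),\qquad u_l=\operatorname{Re}f_l=-\ln\Big|\frac{r_l}{w}\Big|\ge0.\tag{12}$$

Each logarithm has imaginary part at most $\pi/2$ in modulus, so $f_l$ belongs to the Hardy space $H^2$ of the disc. Since $|\tau_j|\le|w|^{2^{j-1}}$, the $u_l$ converge for $y>0$ to a positive harmonic function $u$.

On the real axis $u_l$ is large where the block $W_l$ is nearly transparent, and its mean is $\ln(\mu/\lambda)$ for every $l$. This is the conservation law of a fair random walk absorbed at zero. Such a walk survives $l$ steps with probability of order $l^{-1/2}$, which suggests Eq. (5). The rest of this section proves it.

### Consequences of the reality of the zeros

Let $F$ be a real trigonometric polynomial with only real zeros, vanishing to order $k\ge0$ at a real point $x_0$. Its Hadamard product is

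$$F(x_0+s)=\text{const}\cdot s^ke^{\alpha s}\prod_j(1-s/s_j)e^{s/s_j},$$

with $\alpha$ and $s_j$ real. It shows that $\ln|F|$ is concave between zeros, and that $|F(x_0+iy)|/y^k$ is nondecreasing in $y$. If $k=1$ and $x_1$ is another zero, it also gives

$$|F(x_0+iy)|\ge y\,|F'(x_0)|\sqrt{1+y^2/(x_0-x_1)^2}.\tag{13}$$

For $k=1$ the function $g(s)=|F(x_0+s)/s|$ is log-concave between the two neighboring zeros. Suppose that $F$ has no further zero between $x_0$ and $x_0+s$, that $|F|\le M$ there, and that $|F(x_0+s)|\ge1$. Then $g(s/2)^2\ge g(0)g(s)$ gives

$$|s|\le4M^2/|F'(x_0)|.\tag{14}$$

At the ends of a level-$l$ cell we have $|a_l|\ge1$. The cell therefore contains a band of $\sigma_l$ around its center $x_0$, with $|a_l|=1$ at both band edges. Since $g(0)$ is at least the smaller of the values of $g$ at these edges,

$$\text{length of the band}\ \ge1/|a_l'(x_0)|.\tag{15}$$

Estimates of the type (14) and (15) go back to Last.$^{10}$

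Now suppose $b_{j-1}(x_0)=0$. By Eq. (7), at $x_0$ we have $\zeta_j=1$, $|\zeta_j'|=|b_j'|$, and $b_{j+1}'=2b_j'$. The function $\ln|\zeta_j|$ is positive and harmonic, so $y^{-1}\ln|\zeta_j(x_0+iy)|$ is nonincreasing by Harnack's inequality. Together with Eq. (13), this gives at $x_0+iy$

$$s\le|b_j|\le|\zeta_j|\le e^s,\qquad s=y\,|b_j'(x_0)|.\tag{16}$$

Taking $s=1$ in Eqs. (13) and (16), we find for every other zero $x_1$ of $b_j$ that

$$|x_1-x_0|\ge\frac1{e\,|b_j'(x_0)|}.\tag{17}$$

To a center $x_0$ of level $l$ we attach the two numbers

$$d=1/|b'_{l+2}(x_0)|,\qquad U=u(x_0+id).$$

At this point Eq. (7) gives

$$\frac1{|b'_{l+1}|}=\frac1{2|a_l'b_l|}=2|a_{l+1}|\,d,\qquad |b_j'|=\frac{2^{j-l-2}}d\quad(j\ge l+2).\tag{18}$$

By Eq. (17), the ends of its cell and all other centers of level at most $l$ lie at distance at least $d/e$ from $x_0$.

### Upper bound on the bandwidth

First, we show that $u$ varies by a definite amount near each center. Let $x_0$ have level $l$, and put $j=l+12$ and $\eta=2^{-10}d=1/|b_j'(x_0)|$. By Eq. (12),

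$$u=\ln|\zeta_j|-\ln|c_j|-y-\sum_{k>j}\ln|1-\tau_k|.$$

At the two points $x_0+2i\eta$ and $x_0+4i\eta$, Eq. (16) gives $0\le\ln|\zeta_j|\le4$ and $\sum_{k>j}|\tau_k|\le1/2$. The sum of logarithms is thus at most $\ln2$ in modulus. Moreover $c_j$ vanishes to order 11 at $x_0$, so $|c_j|$ is at least $2^{11}$ times larger at the upper point. Hence

$$u(x_0+2i\eta)-u(x_0+4i\eta)\ge9\ln2-4>1 .$$

So $|\nabla u|\ge1/(2\eta)$ somewhere on the segment joining the two points. Let $\Delta(x_0)$ be the disc of radius $2\eta$ about $x_0+3i\eta$. Since $|\nabla u|^2$ is subharmonic,

$$\iint_{\Delta(x_0)}|\nabla u|^2\,dx\,dy\ge\pi/4.\tag{19}$$

These discs are disjoint. Indeed, suppose $\Delta(x_0)$ meets $\Delta(x_1)$, where the level of $x_1$ is at most that of $x_0$. Comparing heights gives $\eta_1\le5\eta_0$. Then $|x_0-x_1|\le12\eta_0<d_0/e$, which forces $x_1=x_0$.

Second, we use the positivity of $u$ to limit the number of such discs. For $\kappa>0$ the function $1-e^{-\kappa u}$ is nonnegative, with Laplacian $-\kappa^2e^{-\kappa u}|\nabla u|^2$. By the Riesz decomposition, it dominates the Green potential of $\kappa^2e^{-\kappa u}|\nabla u|^2$ in the upper half-plane.

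Let $I$ be a cell or the interval $[0,2\pi]$, and let $z_I$ be the point at height $|I|$ above its midpoint. A center in the interior of $I$ has $d\le e|I|$. On its disc the Green function satisfies

$$\ln\left|\frac{z-\bar z_I}{z-z_I}\right|\gtrsim \frac d{|I|},$$

and Harnack's inequality gives $u\le C_1U$ with $C_1$ absolute. Equation (19) therefore implies

$$\kappa^2\sum_{x_0\in I}d\,e^{-C_1\kappa U}\lesssim|I|\,\big(1-e^{-\kappa u(z_I)}\big).\tag{20}$$

The sum runs over the centers of all levels interior to $I$, and the constant is independent of $I$ and $\kappa$.

Take $I=[0,2\pi]$ and $\kappa=1/\Lambda$. Then the centers with $U\le\Lambda$, of all levels together, satisfy $\sum d\lesssim\Lambda$.

For the centers with $U>\Lambda$, fix a level. The intervals $|x-x_0|<d/(2e)$ are then disjoint, and on them the nontangential maximal function of $u$ exceeds $\Lambda$. The weak-type maximal inequality for positive harmonic functions gives $\sum d\lesssim1/\Lambda$ at each level.

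Let $D_l$ be the sum of $d$ over the centers of level $l$ in one period. Choosing $\Lambda=\sqrt m$, we obtain

$$\sum_{l\le m}D_l\lesssim\Lambda+m/\Lambda\lesssim\sqrt m.\tag{21}$$

Third, we pass from $D_l$ to the bandwidth. Let $Q_l$ be the sum of $1/|b_l'|$ over the zeros of $b_l$ in one period. We have $\sigma_{l+1}=\{|b_l|\le1\}$. In each level-$l$ cell $|b_l|$ is log-concave, and it is at least one at the center. Equation (14) therefore gives $|\sigma_{l+1}|\le8Q_l$.

For $l\geq2$ we split the zeros of $b_{l+1}$ into three classes.

- The zeros of $b_l$ have $|a_l|\ge1$, and contribute at most $Q_l/2$ to $Q_{l+1}$.
- The centers of level $l$ with $|b_l|\le16$ contribute at most $1024D_l$, by Eq. (18).
- The remaining centers of level $l$ contribute at most $|\sigma_l|/32\le Q_{l-1}/4$, by Eqs. (15) and (18).

Thus

$$Q_{l+1}\le\tfrac12Q_l+\tfrac14Q_{l-1}+1024D_l .$$

Summing and using Eq. (21) gives $\sum_{l\le m}Q_l\lesssim\sqrt m$. Since the $\Omega_l$ decrease,

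$$\sum_{l\le m}|\Omega_l|\lesssim\sqrt m,\qquad|\Omega_m|\lesssim m^{-1/2}.\tag{22}$$

As $E(x)$ is Lipschitz, this is the upper bound in Eq. (5).

### Energies with bounded transfer matrices

We now prove the following property, which is the input for Eq. (3).

**(d)** For all large $m$ there is a set of energies $\mathcal E_m$, inside a fixed bounded interval, with $|\mathcal E_m|\gtrsim m^{-1/2}$. For $E\in\mathcal E_m$, the transfer matrix across any stretch of at most $2^m$ sites has norm at most a constant $B$, which depends only on the model parameters.

First, we define a mass on the cells. Let $x_1$ be an end of a level-$l$ cell $I$. For $j\ge l+2$ put $s=y|b'_{j-1}(x_1)|$. At $x_1+iy$, Eqs. (11) and (16) give

$$|\zeta_j-1|\ge2s\max(1,s),\qquad|\zeta_j|\le e^{2s}.$$

Hence $|\operatorname{Log}(1-\tau_j)|\lesssim1+|\ln s|$ for $s\le2$, and $|\operatorname{Log}(1-\tau_j)|\lesssim s^{-2}$ for $s\ge2$. By Eq. (17),

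$$\int_0^\infty|\operatorname{Log}(1-\tau_j(x_1+iy))|\,dy\lesssim\frac1{|b'_{j-1}(x_1)|}\lesssim2^{l-j}|I|.$$

We apply Cauchy's theorem to the half-strip above $I$. This is allowed because the boundary singularities are logarithmic and $\tau_j\to0$ as $y\to\infty$. We obtain

$$\sum_{j\ge l+2}\Big|\int_I\operatorname{Log}(1-\tau_j)\,dx\Big|\lesssim|I|.\tag{23}$$

In particular, the limit

$$\nu(I)=\lim_{j\to\infty}\int_Iu_j\,dx=\int_Iu_{l+1}\,dx+O(|I|)\tag{24}$$

exists. It is nonnegative and additive over children.

Second, we bound the second moment of $\nu$. Let $\theta=\operatorname{Im}f_m$ on the real axis, and let $\theta_l$ be obtained by averaging $\theta$ over each cell of level $l$.

Inside a level-$l$ cell $I$, neither $b_l$ nor $c_l$ vanishes. So $\operatorname{Im}f_l=\arg\zeta_l+x+\text{const}$ varies by at most $2\pi$ on $I$. For $l<m$, the terms $j=l+1,l+2$ of $\theta-\operatorname{Im}f_l$ are bounded. By Eq. (23), the remaining terms have bounded total average on each of the children $I'$ and $I''$. The averages of $\theta$ over the two children therefore differ by $O(1)$, and

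$$\int_I(\theta_{l+1}-\theta_l)^2dx\lesssim\min(|I'|,|I''|).$$

For $l\ge3$, both $\ln|a_{l-2}|$ and $\ln|a_{l-1}|$ are concave inside $I$, so $I\setminus\Omega_{l-2}$ is an interval or empty. It misses the center, which lies in $\sigma_l\subset\Omega_{l-2}$. One child is thus contained in $\Omega_{l-2}$, and the minima above add up to at most $|\Omega_{l-2}|$.

The functions $\theta_1$ and $\theta-\theta_m$ are uniformly bounded, by Eq. (23) and by the bound on the variation respectively. The differences $\theta_{l+1}-\theta_l$ are orthogonal. Hence Eq. (22) gives $\int_0^{2\pi}\theta^2dx\lesssim\sqrt m$.

Since $f_m\in H^2$ is real at $w=0$, the functions $u_m-\ln(\mu/\lambda)$ and $\theta$ have equal $L^2$ norms. With Eq. (24) and the Cauchy-Schwarz inequality, we conclude that

$$\sum_{I\text{ of level }m}\frac{\nu(I)^2}{|I|}\lesssim1+\int_0^{2\pi}u_{m+1}^2\,dx\lesssim\sqrt m.\tag{25}$$

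Third, we estimate the size of $c_l$ against $\nu$. For a level-$l$ cell put $\rho(I)=\max_I|c_l|$, and suppose $\rho(I)\le3$. Then $a_l^2,b_l^2\le10$ and $|a_{l+1}|\le19$ on $I$. Equations (14), (17), and (18) give $|I|\asymp d$, where $d$ belongs to the center $x_0$ of $I$. The Poisson formula for $u_j$ at $x_0+id$ then gives $\nu(I)\lesssim d\,U$.

At $z=x_0+2id$, Eq. (16) gives $|\zeta_{l+2}|\le e^2$ and $\sum_{j>l+2}|\tau_j|\le1/2$. We also have

$$|b_l(z)|\ge|b_l(x_0)|\ge1,\qquad|b_{l+1}(z)|\ge2d\,|b_{l+1}'(x_0)|\ge1/19 .$$

The first identity in Eq. (11) now bounds $|\zeta_{l+1}(z)|$ and $|\zeta_l(z)|$ from above. It also bounds $|1-\tau_{l+1}(z)|$ and $|1-\tau_{l+2}(z)|$ from below. Hence $u(z)\le C-\ln|r_l(z)|$.

Choose $x\in I$ with $|c_l(x)|=\rho(I)$, and let $z'=x+2id$, so that $|c_l(z')|\ge\rho(I)$. Harnack's inequality, applied to the positive harmonic functions $u$, $-\ln|r_l|$, and $\ln|\zeta_l|$, gives

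$$U\lesssim1-\ln|r_l(z')|=1+\ln|\zeta_l(z')|-\ln|c_l(z')|\le C-\ln\rho(I).$$

Thus $\rho(I)\nu(I)\lesssim d\,e^{-\kappa_0U}$ for a fixed $\kappa_0>0$. By Eq. (20) with $\kappa=\kappa_0/C_1$, every cell $I_*$ satisfies

$$\sum_{I\subset I_*,\ \rho(I)\le3}\rho(I)\,\nu(I)\le C_*|I_*|.\tag{26}$$

The sum runs over cells of all levels, and $C_*$ does not depend on $I_*$.

Fourth, we choose $I_*$. We use the convergence of the rescaled traces to a cosine near a transparent energy, an idea due to Liu and Qu.$^{7}$ Both $b_2$ and $b_3$ vanish at $\pi/2$. In the basis of Eq. (8), $A_4$ and $B_4$ at $\pi/2+s$ are therefore both $1+\beta sJ+O(s^2)$, where $\beta=b_4'(\pi/2)\ne0$.

The matrices $A_k$ and $B_k$ are products of $2^{k-4}$ such factors. At $\pi/2+2^{4-k}\xi$ they both tend to $e^{\beta\xi J}$, locally uniformly in $\xi$. That is, $b_k\to\sin\beta\xi$ and $c_k\to0$.

So the level-$k$ cell with left end $\pi/2$ has length $O(2^{-k})$, and its $\rho$ tends to zero. On this cell $u_{k+1}\ge-\ln|c_{k+1}|\ge-\ln(3\rho)$ for large $k$. By Eq. (24), we can fix such a cell $I_*\subset(0,\pi)$ with

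$$\rho(I_*)\le1,\qquad\nu(I_*)\ge(C_*+1)|I_*|.$$

Call a cell $I\subset I_*$ *good* if the sum of $\rho$ along the nested cells from $I_*$ down to $I$, both included, is at most one. By Eq. (7), a cell with $\rho\le1$ has children with $\rho\le2\sqrt2<3$. Along the sequence leading to a cell that is not good, the terms with $\rho\le3$ thus already add up to more than one.

By additivity and Eq. (26), the level-$m$ cells in $I_*$ that are not good have total mass at most $C_*|I_*|$. The good ones therefore have total mass at least $|I_*|$. Let $\mathcal G_m$ be their union. The Cauchy-Schwarz inequality and Eq. (25) give

$$|I_*|^2\le|\mathcal G_m|\sum_{I\text{ of level }m}\frac{\nu(I)^2}{|I|}\lesssim|\mathcal G_m|\sqrt m.\tag{27}$$

We take $\mathcal E_m=E(\mathcal G_m)$, which has measure $\gtrsim m^{-1/2}$. On $\mathcal G_m$ we have $\sum_{l\le m}|c_l|\lesssim1$. By dyadic decomposition, a stretch of at most $2^m$ sites splits into blocks $W_l$ or $\overline W_l$ with $l\le m$, at most two for each $l$. Equation (8) bounds the resulting product uniformly, and the change of basis and its inverse are bounded on $I_*$. This proves (d).

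Finally, $a_m^2\le2$ on a good cell $I$ of level $m$. By Eqs. (14) and (15), its band has length at least $|I|/16$. Hence $|\Sigma_m|\gtrsim|\mathcal G_m|\gtrsim m^{-1/2}$, which completes the proof of (c).

## III. Dynamic Properties of the Thue-Morse chain

Since $H$ couples only neighboring sites, the power series of $e^{-itH}$ gives, for any $C_0\ge2e\|H\|$,

$$|\psi_n(t)|\le2\left(\frac{e\|H\|}{C_0}\right)^{|n-n_0|}\qquad\text{if }|n-n_0|\ge C_0t.\tag{28}$$

In particular $M_p\lesssim t^p$ for $t\ge1$.

### Lower bound

Bounded transfer matrices give time-averaged lower bounds by the method of Ref. 4, which also works at complex energies. We give an argument that holds at each time. Chen and Li$^{11}$ have obtained bounds at each time in the presence of absolutely continuous spectrum, which is absent here.

Set $n_0=0$. Let $m$ be the least integer with $2^m\ge4C_0t$, and put $R=\varepsilon t$. The constants $C_0\ge1$ and $\varepsilon\le1$ are fixed below, in that order, and $t$ is large enough that $R\ge1$ and (d) applies.

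For $E\in\mathcal E_m$ put $\omega=E+i/R$. We expand the product of transfer matrices in powers of $i/R$ and use (d). Across $k\le2^m$ sites, the transfer matrix at $\omega$ then has norm at most $Be^{Ck/R}$. So does its inverse, since the determinant is one.

Let $\phi$ solve $H\phi=\omega\phi$ with $\phi_0=1$ and $\phi_1=0$. It grows at most exponentially, at a rate bounded independently of $\varepsilon$. By Eq. (28) we can fix $C_0$ so that

$$\sum_{|n|>C_0t}|\phi_n\psi_n(t)|\le1.\tag{29}$$

Summing the power series of $e^{-itH}$ term by term gives

$$\sum_n\phi_n\psi_n(t)=e^{-i\omega t},\qquad|e^{-i\omega t}|=e^{1/\varepsilon}.\tag{30}$$

We show that the sites near the origin cannot account for this large value.

Let $\chi_N(n)$ equal one for $|n|\le N$, vanish for $|n|\ge2N$, and be linear in between. For $1\le N\le C_0t$, the vector $(H-\omega)\chi_N\phi$ has $O(N)$ nonzero entries, each $\lesssim N^{-1}e^{CN/R}$. Since $H$ is a symmetric matrix, every $g\in\ell^2$ satisfies

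$$\Big|\sum_n\chi_N(n)\phi_ng_n\Big|\le\|(H-\omega)\chi_N\phi\|\,\|(H-\omega)^{-1}g\|\lesssim\frac{e^{CN/R}}{\sqrt N}\,\|(H-\omega)^{-1}g\|.\tag{31}$$

First take $N=R$ and $g=\psi(t)$. By unitarity the last norm equals $\|G\|$, where $G=(H-\omega)^{-1}\delta_0$. The vector $G$ solves the eigenvalue equation at all $n\ge1$, and the inverse transfer matrices are bounded over $R$ sites. Hence

$$R|G_0|^2\lesssim\|G\|^2=R\operatorname{Im}G_0 .$$

This gives $|G_0|\lesssim1$ and $\|G\|^2\lesssim R$. The left side of Eq. (31) is thus at most a constant $C_2$ that does not depend on $\varepsilon$. We fix $\varepsilon$ so that $e^{1/\varepsilon}\ge C_2+2$.

Next let $g$ be the restriction of $(1-\chi_R)\psi(t)$ to $|n|\le C_0t$. This vector does not depend on $E$. Equations (29) and (30) give $|\sum_n\phi_ng_n|\ge1$. By Eq. (31) with $N=C_0t$, we have $\|(H-\omega)^{-1}g\|^2\gtrsim t$ for every $E\in\mathcal E_m$. The spectral theorem now yields

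$$\pi R\,\|g\|^2=\int_{\mathbb R}\|(H-E-i/R)^{-1}g\|^2\,dE\gtrsim t\,|\mathcal E_m|\gtrsim\frac t{\sqrt{\ln t}} .$$

Since $g$ vanishes for $|n|\le\varepsilon t$ and $|g_n|\le|\psi_n(t)|$, this is Eq. (3). It implies $M_p\gtrsim t^p/\sqrt{\ln t}$ for every $p>0$ and every initial site. This proves (a) and the lower bound in (b).

### Upper bound

We estimate the total probability crossing one bond by a dimension count, in the spirit of the time-bandwidth theorem of Landau and Pollak.$^{12}$ Let $P$ be the projection onto the sites $n>k$, and let $Z=[P,e^{-itH}]$. The squared Hilbert-Schmidt norm $\|Z\|_2^2$ is the sum of $|\langle\delta_n,e^{-itH}\delta_{n_0}\rangle|^2$ over all pairs $n,n_0$ on opposite sides of the bond $(k,k+1)$. We have $\|Z\|\le2$ and

$$Z=-i\int_0^te^{-isH}[P,H]\,e^{-i(t-s)H}\,ds,\tag{32}$$

where the range of $[P,H]$ is spanned by $\delta_k$ and $\delta_{k+1}$.

Choose $l$ with $2^l\le\sqrt t<2^{l+1}$. By Eqs. (5) and (10), the spectrum is covered by at most $3\sqrt t$ disjoint intervals $\Gamma_j$, of total length $\lesssim(\ln t)^{-1/2}$. Put

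$$q_j=\big\lceil e\,t\,|\Gamma_j|+\log_2t\big\rceil .$$

For $0\le s\le t$, we expand $e^{-isE}$ about the midpoint of $\Gamma_j$ up to degree $q_j-1$. The error on $\Gamma_j$ is at most

$$\frac{(t|\Gamma_j|/2)^{q_j}}{q_j!}\le2^{-q_j}\le\frac1t .$$

Let $\Pi$ be the orthogonal projection onto the span of the vectors $H^q\mathbf 1_{\Gamma_j}(H)\delta_n$, over all $j$, $0\le q<q_j$, and $n=k,k+1$. Then

$$\operatorname{rank}\Pi\le2\sum_jq_j\lesssim\frac t{\sqrt{\ln t}}+\sqrt t\,\ln t .$$

Also $\|(1-\Pi)e^{-isH}\delta_n\|\le1/t$ for $n=k,k+1$ and $0\le s\le t$. By Eq. (32), $\|(1-\Pi)Z\|_2\lesssim1$. Therefore, uniformly in the bond,

$$\|Z\|_2^2\le4\operatorname{rank}\Pi+\|(1-\Pi)Z\|_2^2\lesssim\frac t{\sqrt{\ln t}}.\tag{33}$$

The distance $|n-n_0|$ is the number of bonds separating $n$ from $n_0$. If $n_0\in\mathcal B$ and $|n-n_0|\le C_0t$, these bonds lie within distance $C_0t$ of $\mathcal B$. There are $O(|\mathcal B|)$ such bonds, because $|\mathcal B|\ge t$. Summing Eq. (33) over them gives

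$$\sum_{n_0\in\mathcal B}\ \sum_{|n-n_0|\le C_0t}|n-n_0|\,|\langle\delta_n,e^{-itH}\delta_{n_0}\rangle|^2\lesssim\frac{|\mathcal B|\,t}{\sqrt{\ln t}} .$$

In this range $|n-n_0|^p\le(C_0t)^{p-1}|n-n_0|$ for $p\ge1$. By Eq. (28), the remaining sites contribute $O(1)$ to each $M_p$. This proves the upper bound in (b).

### Comparison with the numerical results

The indices below 2 reported in Ref. 3 cannot be asymptotic. The function $t^2/\sqrt{\ln t}$ has logarithmic slope $2-1/(2\ln t)$, which is about $1.93$ at $t=10^3$ and lies in the range found there for the transfer model. This is only an observation. Our bounds contain constants that depend on the coupling, and they do not determine slopes at finite times.

## IV. Summary

The transfer and diagonal models of the Thue-Morse chain reduce to the same recursion for a reflection amplitude. From the positive harmonic function associated with this amplitude, we showed that the approximant of size $N$ has total bandwidth of order $(\ln N)^{-1/2}$. On a set of energies of at least that order, the transfer matrices stay bounded over $N$ sites.

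As a result, the $p$th moment of the wave packet has growth exponent exactly $p$, for every $p>0$, every coupling, and every initial site. The site-averaged variance is of exact order $t^2/\sqrt{\ln t}$. The singular spectrum thus slows the growth of the variance only by a logarithmic factor.

The upper bound was proved for $p\ge1$ and after averaging over at least $t$ initial sites. We have not proved it for a single site or for $p<1$, and we have not treated the nonlinear equation also studied in Ref. 3.
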